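\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\UU}{\mathfrak{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\pf}{\noindent{\it Proof.}\hspace{2ex}}
\newcommand{\epf}{\hspace*{\fill}\rule{1ex}{1.4ex}\medskip}

\title{\bf $G$-functions and intertwining operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a simple $C_2$-cofinite vertex operator algebra of CFT type
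defined over a number field. We prove that products of intertwining
operators, with insertions in modules defined over a number field, are
annihilated by $G$-operators. Consequently every four-point function is a
linear combination of Siegel $G$-functions multiplied by rational powers
and logarithms. Neither complete reducibility nor an integral
representation of the correlation functions is assumed. An integral
version of Huang's $C_1$-cofiniteness argument reduces the problem to a
bound for the $p$-adic radii of convergence of $e^{xL(-1)}$. We obtain
this bound by applying the product formula to determinants of correlation
functions.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

We prove here that the differential equations for products of intertwining
operators are $G$-operators when the vertex operator algebra is simple,
$C_2$-cofinite and of CFT type, and the algebra and the inserted modules
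are defined over a number field. The genus-zero correlation functions of
such an algebra are therefore built from $G$-functions.

A {\it $G$-function} is a power series $\sum a_jz^j$ with algebraic
coefficients which satisfies a linear differential equation over
$\overline{\Q}(z)$, and for which the conjugates of $a_j$ and the common
denominator of $a_0,\dots,a_j$ grow at most exponentially. The condition
on denominators is the restrictive one. The recursion given by a Fuchsian
equation bounds them only by powers of $j!$, even when the exponents are
rational. Equations of geometric origin, that is, those built from
Gauss--Manin connections, are $G$-operators, and the Bombieri--Dwork
conjecture asserts the converse \cite{A1}. For the minimal models and the
Wess--Zumino--Novikov--Witten models, the connection with geometry is
provided by the integral formulas of Dotsenko--Fateev \cite{DF} and
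Schechtman--Varchenko \cite{SV}; see also \cite{BFM}.

For a general vertex operator algebra, differential equations were
constructed by Huang \cite{H2}. He used the Jacobi identity to lower
weights, showed in this way that the correlation functions of
$C_1$-cofinite modules factor through a finitely generated module over a
Noetherian ring, and deduced equations with regular singular points. These
equations are not explicit, and no integral formulas for their solutions
are known in general.

It is nevertheless expected that the equations of every rational conformal
field theory are of geometric origin; see Etingof--Varchenko \cite{EV} and
Godfard \cite{Go}. Some consequences of this expectation have been proved.
The exponents are rational, by Anderson--Moore \cite{AM} and, without
complete reducibility, by Miyamoto \cite{M}. In the semisimple case,
Godfard \cite{Go} constructed complex Hodge structures using Ocneanu
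rigidity. The arithmetic consequence, that the equations are
$G$-operators, has to our knowledge remained open even for rational
theories. The results of Esnault--Groechenig \cite{EG} on the arithmetic
of rigid connections do not settle it, since the equations need not be
rigid.

We establish this arithmetic property in Theorems \ref{main} and
\ref{functions}, for logarithmic as well as rational theories. The first
step is to carry out Huang's argument over a ring of algebraic integers
with finitely many primes inverted. It shows that the $p$-adic radii of
convergence of all the equations are controlled by the divisibility of
$L(-1)^p$ on the modules. This in turn is controlled by the single vector
$L(-2)^p\one$. Suppose that the powers of this vector are not sufficiently
divisible by $p$. We show that a determinant of correlation functions in
weight $K$ is then divisible by a large power of $p$. On average, the
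exponent of this power is at least of order
$p^{-1}\sqrt K\log K\,\dim V_{(K)}$, times a factor measuring the failure
of divisibility. On the other hand, $C_2$-cofiniteness bounds the
logarithmic size of the determinant by a constant times
$\sqrt K\log K\,\dim V_{(K)}$. The product formula then bounds the sum of
the contributions of all primes.

Several ingredients are due to others. The bound on the determinant rests
on the spanning sets of Gaberdiel--Neitzke, Buhl and Miyamoto \cite{GN},
\cite{B}, \cite{M}. The nilpotence argument in Proposition \ref{forms} is
of the kind used by Arakawa \cite{Ar}. The $p$-centers of affine and
Virasoro vertex algebras were studied by Arakawa--Wang \cite{AW} and
Jiao--Li--Mu \cite{JLM}, and Proposition \ref{center}(2) is an analogue of
a formula of Kac--Radul \cite{KR}. Conformal blocks in positive
characteristic are developed by Griffin \cite{Gr}. Comparing the $p$-adic
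and archimedean sizes of a determinant is a standard method of
transcendence theory; see for example \cite{Bo}. We do not prove that the
equations are of geometric origin, and we treat only genus zero.

Our notation for vertex operator algebras is that of \cite{FHL}. For
$G$-functions we refer to \cite{A1} and \cite{DGS}.

Section 1 constructs the integral forms, the determinants and the
differential equations. Section 2 studies the vector $L(-2)^p\one$.
Section 3 contains the main estimate, and Section 4 applies it to
intertwining operators.

\section{Differential equations over rings of integers}

Throughout, $V=\coprod_{n\ge0}V_{(n)}$ is a simple $C_2$-cofinite vertex
operator algebra with $V_{(0)}=\C\one$, conformal element $\omega\neq0$ and
central charge $c$. We put $d_K=\dim V_{(K)}$, with $d_K=0$ for $K<0$, and
write $\tau\in V'$ for the coefficient of $\one$. A {\it module} is a
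grading-restricted generalized module. Every module has finite length
\cite{H3}, and $c$ and the weights of all modules are rational \cite{M}.
The {\it level} of a homogeneous vector in an irreducible module is its
weight minus the lowest weight.

Let $F$ be a number field with ring of integers $O_F$. We assume that $V$
is {\it defined over $F$}: it has an $F$-form $V_F$ which contains $\one$
and $\omega$ and is closed under all the products $u_nw$. A module is
defined over $F$ if it has an $F$-form stable under the modes of $V_F$.
For a finite place $v$ over $p$ we normalize $|p|_v=1/p$ and put
$\mu_v=[F_v:\Q_p]/[F:\Q]$.

Choose $N\ge2$ with $V_{(n)}\subset C_2(V)$ for $n>N$, and a homogeneous
basis $B\subset V_F$ of $\coprod_{0<n\le N}V_{(n)}$ containing $\omega$. A
{\it word} is a product $u=b^1_{n_1}\cdots b^r_{n_r}$ with $r\ge0$ and
$b^i\in B$. Its {\it degree} is $\sum\wt b^i$. It is {\it negative} if all
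$n_i<0$. We need the following result, which is \cite[Lemma 2.4]{M}.

\begin{lemma}\label{span}
A module generated by a vector $w$ is spanned by the vectors
$b^1_{n_1}\cdots b^r_{n_r}w$ with $b^i\in B$ and $n_1<\cdots<n_r$.
\end{lemma}

In particular, $V_{(n)}$ is spanned by vectors $u\one$ with $u$ a negative
word of degree at most $n$, and of degree less than $n$ if $n>N$.

For a change of coordinate
$\rho(x)=\sum_{j\ge1}\rho_jx^j=\rho_1\exp(\sum_{j>0}c_jx^{j+1}\partial_x)x$,
put $U(\rho)=\rho_1^{L(0)}\exp(\sum_{j>0}c_jL(j))$. This is a
representation of the group of such changes, and
\begin{equation}\label{change}
U(\rho)Y(a,x)U(\rho)^{-1}=Y(U(\rho_x)a,\rho(x)),\qquad
\rho_x(y)=\rho(x+y)-\rho(x);
\end{equation}
see \cite{H1} or \cite[Chapter 6]{FB}.

Fix a positive integer $D$, divisible by $(2N)!$, by the discriminant of
$F$ and by the denominator of $c$, such that the following finitely many
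numbers lie in $D^{-1}O_F$:
\begin{enumerate}
\item[(a)] the coefficients in an expression of each $b_jb'$
($b,b'\in B$, $j\ge0$) by negative words of degree less than
$\wt b+\wt b'$ applied to $\one$;
\item[(b)] the coefficients in an expression of each $(b_{-1})^{N+1}\one$
by negative words of degree less than $(N+1)\wt b$ applied to $\one$;
\item[(c)] the matrix entries of $L(1)^j/j!$ in the basis $B\cup\{\one\}$,
and the coefficients of the matrix entries of $U(\rho)$ in this basis,
which are polynomials in $\rho_1^{\pm1},\rho_2,\dots,\rho_{N+1}$.
\end{enumerate}
By the iterate formula, a mode of $u\one$, with $u$ a negative word, is an
integral combination of words of the same degree as $u$, and the sum is
finite on each vector. The commutator formula and (a) therefore give:
\begin{equation}\label{comm}
\begin{array}{c}
[b_m,b'_n]\mbox{ is a $D^{-1}O_F$-combination, finite on each vector,}\\
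\mbox{of words of degree less than }\wt b+\wt b'.
\end{array}
\end{equation}

Let $W$ be an irreducible module defined over $F$. Choose an $F$-basis of
its lowest weight space. Choose a multiple $D_W$ of $D$ such that
$O_F[1/D_W]$ contains the lowest weight and the matrix entries of the
operators $b_{\wt b-1}$, $b\in B$, in this basis. For a ring
$A\supset O_F[1/D_W]$ contained in a field extension of $F$, let $W_A$ be
the $A$-span of all words applied to the chosen basis. For $W=V$ we take
the basis $\{\one\}$ and $D_V=D$.

\begin{prop}\label{forms}
Let $A$ be as above.
\begin{enumerate}
\item The space $W_A$ is spanned by words in weight-raising modes applied
to the chosen basis. In particular, each homogeneous subspace is finitely
generated over $A$.
\item Every homogeneous element of $W_A$ of sufficiently large level is a
sum of elements $b_{-m}w$ with $b\in B$, $m\ge1$ and $w\in W_A$.
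\end{enumerate}
\end{prop}

\pf
Consider a word applied to a basis vector. If some letter does not raise
weights, move the rightmost such letter to the right end. There it acts as
zero or preserves the $A$-span of the basis. By (\ref{comm}), all the
resulting terms have smaller degree. We call this operation a
{\it reduction step}. Induction on the degree proves (1).

Filter $W_A$ by the degree of words. By (\ref{comm}), the symbols
$\bar b_n$ are commuting operators on the associated graded space, which
they generate from the chosen basis. The symbols of modes which do not
raise weights kill the basis and hence vanish. Thus
$\bar b(x)=\sum_{n\le\wt b-2}\bar b_nx^{-n-1}$ is a Laurent series over a
commutative ring. By (b), $\bar b(x)^{N+1}=0$, so each $\bar b_n$ is
nilpotent. Only finitely many nonzero $\bar b_n$ have $n\ge0$. The quotient
of the graded space by the images of the $\bar b_n$ with $n<0$ is therefore
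zero in large levels. Induction on the degree proves (2).
\epf

We next construct the determinants.

\begin{prop}\label{det}
There is a constant $C$ with the following property. For each $K\ge0$
there are words $u_i,u_i'$ ($1\le i\le d_K$) such that the $u_i\one$ form
a basis of $V_{(K)}$, the number
$\Delta_K=\det\big(\tau(u_j'u_i\one)\big)\in F$ is nonzero, and
\begin{equation}\label{upper}
-\sum_{v\in S}\mu_v\log|\Delta_K|_v\le C\,d_K\sqrt{K+1}\,\log(K+2)
\end{equation}
for every finite set $S$ of finite places prime to $D$.
\end{prop}

\pf
In this proof $C$ denotes various constants depending only on $V$ and the
choices above. Since $V$ is simple, $V'$ is generated by $\tau$. Apply
Lemma \ref{span} to $\one\in V$ and to $\tau\in V'$. In a nonzero spanning
vector of weight $K$ we have $n_r<N$, and so
$$K\ge-\sum n_i\ge r(r-1)/2-rN.$$
Hence $r\le C\sqrt{K+1}$, and all partial products have weight at most
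$C(K+1)$. The adjoint of a mode of an element of $B$ is a combination of
modes of elements of $B\cup\{\one\}$. We can therefore choose bases
$u_i\one$ of $V_{(K)}$ and $\tau\circ u_j'$ of its dual such that each word
$u_j'u_i$ has degree at most $C\sqrt{K+1}$ and height at most $C(K+1)$.
Here the {\it height} of a word is the largest weight of its partial
products, taken from the right.

Now compute $\tau(u\one)$ by reduction steps, for a word $u$ of degree at
most $d$ and height at most $H$. Words with a partial product of negative
weight kill $\one$ and are discarded. The remaining words involve only
modes $b_n$ with $|n|\le H+N$.

Write each commutator in a reduction step as a sum of normally ordered
products. These have at most $2N$ letters, and the modes $b_n$ with
$n\ge0$ stand on the right. Each of these modes raises weights by less
than $N$, so the step increases the height by at most $2N^2$. The number
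of new words is bounded by a fixed polynomial in $d$ and $H$. So are the
archimedean absolute values of their coefficients, each of which is a
number from (a) times boundedly many binomial coefficients with bounded
lower index.

The process ends after at most $d$ steps, and $\tau$ kills every nonempty
word in weight-raising modes applied to $\one$. Thus
$D^d\tau(u\one)\in O_F$, and all conjugates of $\tau(u\one)$ have absolute
value at most $(d+H+2)^{Cd}$.

Lemma \ref{span} also gives $\log d_K\le C\sqrt{K+1}\log(K+2)$ when
$d_K\ne0$. Expanding the determinant, we find that the places outside $S$
contribute at most the right-hand side of (\ref{upper}) to the product
formula for $\Delta_K$. This proves (\ref{upper}).
\epf

We now recall the module used in \cite{H2}. Let $W_0,\dots,W_{n+1}$ be
modules defined over $F$, and fix $l$ with $1\le l\le n$. Let $z_l=z$ be a
variable, let $z_{n+1}=0$, and let the other $z_i$ ($1\le i\le n$) be
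distinct nonzero elements of $F$. Put
$$R=F[z,(z-z_i)^{-1}\ (i\ne l)],\qquad
T=R\otimes W_{0,F}\otimes\cdots\otimes W_{n+1,F}.$$
Let $f\in R[x,(x-z_1)^{-1},\dots,(x-z_{n+1})^{-1}]$ have the expansion
$\sum_kf_{i,k}(x-z_i)^k$ at $z_i$ and the expansion $\sum_kf_{0,k}x^k$ at
$\infty$. For $a\in V_F$, let $a_k^*$ be the operator on $W_0$ adjoint to
$a_k$ on $W_0'$; it has weight $k+1-\wt a$. Let $J\subset T$ be the span of
the elements
\begin{equation}\label{ward}
\sum_kf_{0,k}\,a_k^*w_0\otimes w_1\otimes\cdots\otimes w_{n+1}
-\sum_{i=1}^{n+1}\sum_kf_{i,k}\,w_0\otimes\cdots\otimes a_kw_i\otimes
\cdots\otimes w_{n+1}.
\end{equation}
Let $\nabla$ be $d/dz$ plus the action of $L(-1)$ on the factor $W_l$. Its
commutator with the operator in (\ref{ward}) is the same operator with $f$
replaced by $\partial f/\partial z$. Hence $\nabla$ preserves $J$, and
$$\M=F(z)\otimes_R(T/J)$$
is a differential module over $F(z)$.

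For a finite-dimensional differential module with basis $\mathbf e$, write
$\nabla^j\mathbf e=G_j\mathbf e$. The {\it generic radius of convergence}
at a finite place $v$ is
$$R_v(\M)=\min\Big\{1,\ \liminf_{j\to\infty}|G_j/j!|_v^{-1/j}\Big\},$$
where $|\cdot|_v$ is the Gauss norm. It is positive and independent of the
basis. In a short exact sequence, the radius of the middle term is the
smaller of the other two radii \cite[Chapter IV]{A1}. We put $R_v(0)=1$.

For $W$ irreducible and $v\nmid D_W$, let $\|\cdot\|_v$ be the norm on
$W_F\otimes F_v$ whose unit ball is $W_{O_v}$, where $O_v$ is the ring of
integers of $F_v$. Put
$$r_v(W)=\inf_{w\in W_F}\min\Big\{1,\
\liminf_{j\to\infty}\|L(-1)^jw/j!\|_v^{-1/j}\Big\}.$$

\begin{thm}\label{huang}
If all the $W_i$ are irreducible, then $\M$ is finite-dimensional, and
$R_v(\M)\ge r_v(W_l)$ for all but finitely many $v$.
\end{thm}

\pf
Let $A$ be obtained from $O_F$ by inverting an integer, so that it contains
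all $1/D_{W_i}$, the constants $z_i$ and the inverses of their differences.
Define $R_A$ and $T_A$ as above, using $A$ and the $W_{i,A}$. Grade $T_A$
by the total level, with $R_A$ in degree zero. We claim that, modulo $J$,
every element of $T_A$ is congruent to an element of $T_A$ whose level is
below a fixed bound. The argument is that of \cite[Proposition 1.1]{H2}.

By Proposition \ref{forms}(2), it is enough to lower the level of a tensor
in which some factor has the form $b_{-m}w_i$. If $i\ge1$, use
(\ref{ward}) with $a=b$ and $f=(x-z_i)^{-m}$. The other terms involve
$b_k$ with $k\ge0$, or $b_k^*$ with $k<0$. They have smaller level, and
they lie in $T_A$ by (c).

If $i=0$, the formula for adjoint modes and (c) express $b_{-m}$ as an
$A$-combination of operators $(b')^*_k$ with $b'\in B$, $\wt b'\le\wt b$
and $k\ge0$. Use (\ref{ward}) with $a=b'$ and $f=x^k$. The other terms
raise the level by at most $\wt b'-1$, which is less than the weight
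$\wt b+m-1$ of $b_{-m}$. This proves the claim.

By Proposition \ref{forms}(1), the image of $T_A$ in $\M$ is a finitely
generated $R_A$-module. So $\M$ has a finite basis consisting of classes of
decomposable tensors with constant coefficients. If $A\subset O_v$, the
elements of $R_A$ have Gauss norm at most $1$. Hence there is a constant
$C_v$ such that the coordinates of $[w_0\otimes\cdots\otimes w_{n+1}]$ have
Gauss norm at most $C_v\prod\|w_i\|_v$. Since
$$\nabla^j[w_0\otimes\cdots\otimes w_{n+1}]
=[w_0\otimes\cdots\otimes L(-1)^jw_l\otimes\cdots\otimes w_{n+1}],$$
the inequality follows.
\epf

\section{The Virasoro field modulo $p$}

In this section $v\nmid D$ is a place over $p$. Thus $p>2N$, the place $v$
is unramified, and $c\in\Z_{(p)}$. Let $k$ be a finite extension of $F_v$
with ring of integers $O$. Let $W$ be an irreducible module defined over
$F$ with $v\nmid D_W$; the case $W=V$ is included.

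Let $\UU$ be the $O$-span of those homogeneous operators on $W_k$ which
agree, on each subspace of bounded level, with an $O$-combination of
words. This ring preserves $W_O$ and contains the modes of all elements of
$V_O$. Put
$$\zeta=L(-2)^p\one\in V_O,\qquad
\hat L_n=\begin{cases}L(n)^p-L(pn)&\mbox{if }p\mid n,\\
L(n)^p&\mbox{if }p\nmid n.\end{cases}$$
Let $Z_n$ be the coefficient of $x^{-p(n+2)}$ in $Y(\zeta,x)$. It has
weight $-pn$. We have $Z_{-2}=\zeta_{-1}$, and $Z_n\one=0$ for $n\ge-1$.

In characteristic $p$, the Virasoro algebra is a restricted Lie algebra
\cite{JLM}. The operation $\xi\mapsto\xi^{[p]}$ lifts the $p$-th power of
vector fields, where $L(n)$ corresponds to $-y^{n+1}\partial_y$. The map
$\xi\mapsto\xi^p-\xi^{[p]}$ is additive and $p$-semilinear, and it sends
$L(n)$ to $\hat L_n$. We shall also use the identity
\begin{equation}\label{zero}
(y^{-1}\partial_y)^p=0\quad\mbox{in characteristic }p.
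\end{equation}
It holds because $m(m-2)\cdots(m-2p+2)$ is divisible by $p$ for every
integer $m$.

\begin{lemma}\label{field}
Coefficientwise, $Y(\zeta,x)\equiv\sum_{n\in\Z}\hat L_nx^{-p(n+2)}$ modulo
$p\UU$.
\end{lemma}

\pf
Let $T_+$ and $T_-$ be the regular and singular parts of $Y(\omega,x)$.
Then
$$Y(\zeta,x)=\sum_i\binom piT_+^iT_-^{p-i}\equiv T_+^p+T_-^p.$$
The series $T_+$ and $T_-$ have coefficients in the restricted subalgebras
spanned by the $L(n)$ with $n\le-2$ and with $n\ge-1$, respectively. Both
subalgebras embed in the algebra of vector fields, and there $T_\pm$ is an
expansion of $\mp(y-x)^{-1}\partial_y$. By (\ref{zero}),
$T_\pm^{[p]}=0$. The lemma follows from semilinearity.
\epf

\begin{lemma}\label{primary}
For a change of coordinate $\rho$ over any commutative
$\Z_{(p)}$-algebra, $U(\rho)\zeta\equiv\rho_1^{2p}\zeta$ modulo $p$.
\end{lemma}

\pf
We may work in the vacuum module of the Virasoro algebra over $\Z_{(p)}$
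with central charge $c$. By (\ref{change}) for $a=\omega$, the operator
$U(\rho)$ preserves this module, and
$$\xi=U(\rho)L(-2)U(\rho)^{-1}=\sum_{i\ge-2}a_iL(i)+a'c.$$
Here $a_{-2}=\rho_1^2$, and $a_i$ and $a'$ are polynomials in
$\rho_1^{\pm1},\rho_2,\dots$ over $\Z[1/6]$. The vector field underlying
$\xi$ is obtained from $-y^{-1}\partial_y$ by a change of coordinate. By
(\ref{zero}), $\xi^{[p]}$ is central. Since $\hat L_i\one=0$ for
$i\ge-1$, semilinearity gives
$$U(\rho)\zeta=\xi^p\one\equiv\rho_1^{2p}\zeta+s(\rho)\one,$$
where $s$ is a polynomial over $\F_p$ in finitely many coefficients of
$\rho$.

To prove that $s=0$, it suffices to consider $\rho$ over
$\overline{\F}_p$ with $\rho_1=1$. On this group $s$ is an additive
character. The weight-one subspace of the vacuum module is zero, so $s$
vanishes on the one-parameter subgroup $e^{tL(1)}$. On $e^{tL(2)}$ its
value is
$$t^p\,\tau\big(L(2)^p\zeta/p!\big)=t^p\prod_{i=0}^{p-1}(c/2+4i)\equiv0.$$

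These two subgroups generate a dense subgroup. Indeed, the commutator of
$x+ax^{i+1}+\cdots$ and $x+bx^{j+1}+\cdots$ is
$x\pm(i-j)ab\,x^{i+j+1}+\cdots$, and every integer $m\ge3$ can be written
as $i+j$ with $i\in\{1,2\}$, $j\ge1$ and $p\nmid i-j$. Hence $s=0$.
\epf

\begin{prop}\label{center}
For $m,n\in\Z$ the following hold.
\begin{enumerate}
\item $[Z_m,\UU]\subset p\UU$.
\item $[Z_m,Z_n]\in pO\,Z_{m+n}+p^2\UU$.
\item Let $j\ge1$ be prime to $p$, and let $g=e^{tL(j)}$ with $t$ a formal
variable. Then $g\UU g^{-1}\subset\UU[[t]]$, and
$$gZ_mg^{-1}\equiv\sum_{i\ge0}\alpha_it^{pi}Z_{m+ij}
\pmod{p\UU[[t]]},$$
where $\alpha_i\in\Z_{(p)}$, $\alpha_0=1$ and $\alpha_1=j-m$.
\end{enumerate}
\end{prop}

\pf
By Lemma \ref{field}, each $\zeta_i$ with $i\ge0$ is congruent modulo
$p\UU$ either to $0$ or to some $\hat L_n$ with $n\ge-1$. For $b\in B$ we
have
$$\hat L_{-1}b=p!\,b_{-p-1}\one,\qquad
\hat L_0b=((\wt b)^p-\wt b)\,b,\qquad \hat L_nb=0\quad(n\ge1).$$
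Thus $\zeta_ib\in pV_O$ for all $i\ge0$, and the commutator formula gives
(1).

For (2), work first on $V$. Write $\zeta_i=\hat L+pu$, where $i\ge0$,
$u\in\UU$, and $\hat L$ is $0$ or $\hat L_n$ with $n\ge-1$. Then
$u\one=0$, so $u\zeta=[u,Z_{-2}]\one\in pV_O$ by (1). Hence
$\zeta_i\zeta\equiv\hat L\zeta$ modulo $p^2V_O$. Now
$$\hat L_{-1}\zeta=p!\,\zeta_{-p-1}\one,\qquad
\hat L_0\zeta=((2p)^p-2p)\,\zeta,$$
and $\hat L_n\zeta=0$ for $n\ge3$. For $n=1,2$, the vector
$\hat L_n\zeta$ is $p!$ times the coefficient of $t^p$ in
$e^{tL(n)}\zeta$. It lies in $p^2V_O$ by Lemma \ref{primary}. Therefore
$$\zeta_i\zeta\in pO\,\zeta+pO\,\zeta_{-p-1}\one+p^2V_O\qquad(i\ge0).$$
The modes of $\zeta_{-p-1}\one$ are integer multiples of modes of $\zeta$.
The commutator formula and a comparison of weights now give (2).

For (3), note that $g=U(\rho)$ with $\rho(x)=x(1-jtx^j)^{-1/j}$. This
series has coefficients in $\Z_{(p)}[t]$ because $p\nmid j$. By
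(\ref{change}) and (c), $gb_ng^{-1}\in\UU[[t]]$ for $b\in B$, which gives
the first assertion. By (\ref{change}) and Lemmas \ref{field} and
\ref{primary},
$$gY(\zeta,x)g^{-1}\equiv\sum_nZ_n
\big(\rho'(x)^2\rho(x)^{-n-2}\big)^p.$$
Since $\rho'(x)^2\rho(x)^{-n-2}=x^{-n-2}(1+(2j-n)tx^j+\cdots)$ is
$x^{-n-2}$ times a series in $tx^j$, the second assertion follows by
comparing coefficients.
\epf

\section{The $p$-adic radii of convergence}

Let $v\nmid D$ be a place over $p$, and let $e\ge3$ be an integer. We apply
Section 2 with
$$k=F_v(\varpi),\qquad\varpi^e=p,\qquad\sigma=\varpi^{e-3}.$$
Then $\varpi$ is a uniformizer of $O$ and $p=\sigma\varpi^3$. Let
$\UU_\sigma$ be the ring generated by $\UU$ and all the $Z_m/\sigma$, and
put $X=Z_{-2}/\sigma$.

\begin{defn}
{\rm The pair $(v,e)$ is {\it exceptional} if
$X^m\one\notin\varpi\,\UU_\sigma\one$ in $V_k$ for every $m\ge0$.}
\end{defn}

We show that a pair which is not exceptional gives a large radius of
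convergence, and that an exceptional pair makes the determinants
$\Delta_K$ highly divisible.

\begin{prop}\label{good}
Suppose that $(v,e)$ is not exceptional. Let $W$ be an irreducible module
defined over $F$ with $v\nmid D_W$. Then
$$\log\frac1{r_v(W)}\le\Big(\frac1{p(p-1)}+\frac3{pe}\Big)\log p.$$
\end{prop}

\pf
Put $W_\sigma=\UU_\sigma W_O$ and $y_n=Z_n/\sigma$. By Proposition
\ref{center},
\begin{equation}\label{ycomm}
[y_n,\UU]\subset\varpi^3\UU,\qquad
[y_m,y_n]\in\varpi^3O\,y_{m+n}+\varpi^6\UU.
\end{equation}
For $n\ge1$, $Z_n$ kills the lowest weight space. By Lemma \ref{field},
$Z_0$ acts on the lowest weight space of $W_O$ as $h^p-h\equiv0$ modulo
$p$, where $h\in\Z_{(p)}$ is the lowest weight. Hence
$y_nW_O\subset W_O$ for $n\ge0$. By (\ref{ycomm}) and induction on the
number of factors, $W_\sigma$ is spanned by ordered monomials in
$y_{-1},y_{-2},\dots$ applied to $W_O$. Its homogeneous subspaces are thus
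finitely generated over $O$.

By hypothesis, $X^q\one\in\varpi\,\UU_\sigma\one$ for some power $q$ of
$p$. Lemma \ref{field} shows that $\UU_\sigma$ contains all modes of
$\zeta/\sigma$. The space $\UU_\sigma\one$ is spanned by products of modes
of elements of $B\cup\{\zeta/\sigma\}$ applied to $\one$. By the iterate
formula, the modes of its elements preserve $W_\sigma$. Therefore
$Y(X^q\one,x)$ acts as zero on $W_\sigma/\varpi W_\sigma$. On this quotient
the $y_n$ commute, and
$$Y(X^q\one,x)=\Big(\sum_ny_nx^{-p(n+2)}\Big)^q
=\sum_ny_n^qx^{-qp(n+2)}.$$
So $y_n^q=0$ on the quotient for every $n$.

By Nakayama's lemma, $W_\sigma$ is spanned by ordered monomials in the
$y_{-n}$, with all exponents less than $q$, applied to $W_O$. In level $K$,
such a monomial has at most $q(\sqrt{2K}+1)$ factors. It follows that
$\sigma^iw'\in W_O$ whenever $w'\in W_\sigma$ has level $K$ and
$i\ge q(\sqrt{2K}+1)$.

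Finally, $L(-1)^p\in Z_{-1}+p\UU\subset\sigma\UU_\sigma$. For fixed $w$ we
obtain $\|L(-1)^jw\|_v\le|\sigma|_v^{\,j/p-O(\sqrt j)}$. Since
$|j!|_v\ge p^{-j/(p-1)}$ and $|\sigma|_v=p^{-(1-3/e)}$, the proposition
follows.
\epf

For the exceptional case we construct an increasing sequence of lattices
in $V_k$. Put
$$I_p=\{n\ge3:\ p\nmid(n-1)(n-2)\}.$$
Fix $n\ge3$. Put $\sigma_m=\sigma\varpi$ if $m\ge-1$, or if $-m\in I_p$ and
$-m<n$. Put $\sigma_m=\sigma$ for all other $m$. Let $\UU_n$ be the ring of
operators on $V_k$ generated by $\UU$ and all the $Z_m/\sigma_m$. Since
$p=\sigma\varpi^3$, Proposition \ref{center}(1) and (2) give
\begin{equation}\label{almost}
[Z_m/\sigma_m,\UU_n]\subset\varpi\,\UU_n\qquad(m\in\Z).
\end{equation}
Put $X_n=Z_{-n}/\sigma\in\UU_n$. If $n\in I_p$, then $\UU_{n+1}$ is
generated by $\UU_n$ and $X_n/\varpi$. Otherwise $\UU_{n+1}=\UU_n$. Define
$$\Lambda_n=\{w\in V_k:\ X^mw\in\UU_n\one\mbox{ for some }m\ge0\},\qquad
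\bar\Lambda_n=\Lambda_n/\varpi\Lambda_n.$$
These spaces are graded, and
$V_O\subset\Lambda_3\subset\Lambda_4\subset\cdots$.

\begin{lemma}\label{inj}
The space $\Lambda_n$ is stable under $\UU_n$, and $X$ is injective on
$\bar\Lambda_n$. If $n\in I_p$, then $X_n$ is also injective on
$\bar\Lambda_n$, and no nonzero element $X^m\one$ of $\bar\Lambda_n$ lies
in $X_n\bar\Lambda_n$.
\end{lemma}

\pf
Let $w\in\Lambda_n$. Some $\varpi^iw$ lies in $\UU_n\one$, and so does some
$X^mw$. Hence, for all sufficiently large $m$,
\begin{equation}\label{large}
\varpi^iX^{m-i}w\in\UU_n\one\qquad(0\le i\le m).
\end{equation}
By (\ref{almost}), $X^mu\in\sum_i\varpi^i\UU_nX^{m-i}$ for $u\in\UU_n$.
Thus $uw\in\Lambda_n$. If $Xw\in\varpi\Lambda_n$, then
$w/\varpi\in\Lambda_n$ by definition, so $X$ is injective on
$\bar\Lambda_n$.

Now let $n\in I_p$ and $g=e^{tL(n-2)}$. If $\sigma_m=\sigma\varpi$, then
$m\ge1-n$, and so $m+i(n-2)\ge-1$ for all $i\ge1$. Proposition
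\ref{center}(3) therefore gives $g\UU_ng^{-1}\subset\UU_n[[t]]$. Since
$g\one=\one$ and $L(n-2)$ lowers weights, $g$ maps $\UU_n\one$ into
$(\UU_n\one)[t]$. Also $Z_m/\sigma\in\varpi\,\UU_n$ for $m\ge-1$, so the
same proposition gives
\begin{equation}\label{conj}
gXg^{-1}\equiv X,\qquad gX_ng^{-1}\equiv X_n+(2n-2)t^pX
\pmod{\varpi\,\UU_n[[t]]}.
\end{equation}
The first congruence holds also for $g^{-1}Xg$. Together with
(\ref{almost}) it shows that
$$X^mg=g(g^{-1}Xg)^m\in g\sum_i\varpi^i\UU_n[[t]]X^{m-i}.$$
By (\ref{large}), $g$ maps $\Lambda_n$ into $\Lambda_n[t]$. It thus induces
a map $\bar\Lambda_n\to\bar\Lambda_n[t]$.

Suppose that $w\in\bar\Lambda_n$ and that $X_nw$ is either $0$ or
$X^m\one$. In both cases $X_nw$ is fixed by $g$. By (\ref{conj}),
$$\big(X_n+(2n-2)t^pX\big)\,gw=X_nw.$$
Assume $w\ne0$, and let $t^jw'$ be the term of highest degree in the
nonzero polynomial $gw$. The coefficient of $t^{j+p}$ gives
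$(2n-2)Xw'=0$. This is impossible, since $p\nmid2n-2$ and $X$ is injective.
Hence $w=0$, which proves both remaining assertions.
\epf

\begin{prop}\label{bad}
If $(v,e)$ is exceptional, then for every $K\ge0$,
$$-\log|\Delta_K|_v\ \ge\ \frac{\log p}{e}\sum_{n\in I_p}\sum_{j\ge1}
d_{K-jpn}.$$
\end{prop}

\pf
We first show by induction that $\one\notin\varpi\Lambda_n$. This is
equivalent to $X^m\one\notin\varpi\,\UU_n\one$ for all $m$.

For $m\ge-1$, the operator $Z_m/(\sigma\varpi)$ kills $\one$, and its
commutator with $\UU_\sigma$ lies in $\UU_\sigma$ by (\ref{ycomm}). Hence
$\UU_3\one=\UU_\sigma\one$, and the case $n=3$ is the hypothesis.

Assume the assertion for $n$. We may assume $n\in I_p$. By (\ref{almost}),
the space $\sum_j(X_n/\varpi)^j\Lambda_n$ is stable under $\UU_{n+1}$, so
it contains $\UU_{n+1}\one$. If the assertion fails for $n+1$, then for
some $m$ we can write
$$X^m\one=\varpi\sum_{j=0}^{J}(X_n/\varpi)^jw_j,\qquad w_j\in\Lambda_n.$$
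Take $J$ minimal. If $J\ge2$, multiplication by $\varpi^{J-1}$ gives
$X_n^Jw_J\in\varpi\Lambda_n$. Then $w_J\in\varpi\Lambda_n$ by Lemma
\ref{inj}, and the last term can be absorbed into the preceding one. So
$J\le1$, and $X^m\one\in X_n\bar\Lambda_n$. But $X^m\one\ne0$ in
$\bar\Lambda_n$, by the induction hypothesis and the injectivity of $X$.
This contradicts Lemma \ref{inj} and completes the induction.

It follows that the weight-zero part of $\Lambda_n$ is $O\one$. The
functionals $\tau\circ u_j'$ of Proposition \ref{det} therefore take values
in $O$ on the weight-$K$ part $\Lambda_{n,K}$. Since they form a basis of
the dual space, $\Lambda_{n,K}$ is a free $O$-module of rank $d_K$.

Let $n\in I_p$. By Lemma \ref{inj}, the subspaces
$X_n^j\bar\Lambda_{n,K-jpn}$ form a decreasing flag in
$\bar\Lambda_{n,K}$ with dimensions $d_{K-jpn}$. Choose a basis adapted to
this flag. Lift each basis vector to an element $X_n^jw$, with
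$w\in\Lambda_n$ and $j$ as large as possible. The lifts form a basis of
$\Lambda_{n,K}$, and $\varpi^{-j}X_n^jw\in\Lambda_{n+1,K}$. Therefore
$$\operatorname{length}_O(\Lambda_{n+1,K}/\Lambda_{n,K})\ge
\sum_{j\ge1}d_{K-jpn}.$$

Now take $n>\max(K,2)$. The vectors $u_i\one$ lie in $\Lambda_{3,K}$, and
the functionals $\tau\circ u_j'$ are integral on $\Lambda_{n,K}$. So the
$\varpi$-adic order of $\Delta_K$ is at least the length of
$\Lambda_{n,K}/\Lambda_{3,K}$. Since $|\varpi|_v=p^{-1/e}$, the
proposition follows.
\epf

For $v\nmid D$, let $e_v$ be the least $e\ge3$ for which $(v,e)$ is
exceptional. Put $e_v=\infty$ if there is no such $e$. We write $p_v$ for
the residue characteristic of $v$.

\begin{thm}\label{local}
We have
$$\sum_{v\nmid D}\mu_v\frac{\log p_v}{p_ve_v}<\infty.$$
Consequently, for every irreducible module $W$ defined over $F$,
$$\sum_{v\nmid D_W}\mu_v\log\frac1{r_v(W)}<\infty.$$
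\end{thm}

\pf
Let $S$ be a finite set of places $v\nmid D$ with $e_v<\infty$.
Propositions \ref{det} and \ref{bad} give, for every $K$,
\begin{equation}\label{compare}
\sum_{v\in S}\mu_v\frac{\log p_v}{e_v}\sum_{n\in I_{p_v}}\sum_{j\ge1}
d_{K-jp_vn}\le C\,d_K\sqrt{K+1}\,\log(K+2).
\end{equation}
We average this inequality over $K$. In what follows, $C$ denotes various
constants independent of $S$.

For $0<\beta\le1/2$, put $\chi(\beta)=\sum_Kd_Ke^{-\beta K}$. Write
$\langle\,\cdot\,\rangle$ for the mean with respect to the probabilities
$d_Ke^{-\beta K}/\chi(\beta)$. By Lemma \ref{span},
$$1\le\chi(\beta)\le\prod_{m\ge1}(1+|B|e^{-\beta m})\le e^{|B|/\beta}.$$
Jensen's inequality then gives
$$\langle\beta K/2\rangle\le\log\big(\chi(\beta/2)/\chi(\beta)\big)
\le2|B|/\beta.$$
Considering the ranges $K\le\beta^{-2}$ and $K>\beta^{-2}$ separately, we
have
$$\sqrt{K+1}\,\log(K+2)\le C(\beta^{-1}+\beta K)\log(1/\beta).$$
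Hence $\langle\sqrt{K+1}\log(K+2)\rangle\le C\beta^{-1}\log(1/\beta)$.

Multiply (\ref{compare}) by $e^{-\beta K}/\chi(\beta)$ and sum over $K$.
We obtain
$$\sum_{v\in S}\mu_v\frac{\log p_v}{e_v}\sum_{n\in I_{p_v}}
\frac1{e^{\beta p_vn}-1}\le C\,\frac{\log(1/\beta)}{\beta}.$$
For fixed $p$, the set $I_p$ consists of $p-2$ residue classes modulo $p$.
So, as $\beta\to0$,
$$\sum_{n\in I_p}\frac1{e^{\beta pn}-1}\sim
\Big(1-\frac2p\Big)\frac{\log(1/\beta)}{\beta p}.$$
Letting $\beta\to0$ with $S$ fixed gives
$$\sum_{v\in S}\mu_v\Big(1-\frac2{p_v}\Big)\frac{\log p_v}{p_ve_v}\le C.$$
Since $p_v\ge5$ and $S$ is arbitrary, the first assertion follows.

For the second assertion it suffices to prove
\begin{equation}\label{radius}
\log\frac1{r_v(W)}\le\Big(\frac1{p_v(p_v-1)}+\frac4{p_ve_v}\Big)\log p_v.
\end{equation}
If $4\le e_v<\infty$, apply Proposition \ref{good} with $e=e_v-1$. If
$e_v=\infty$, apply it for all $e$ and let $e\to\infty$. If $e_v=3$, use
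the bound $r_v(W)\ge p_v^{-1/(p_v-1)}$, which holds because $L(-1)$
preserves $W_{O_v}$.
\epf

\begin{rema}
{\rm The proof depends on the factor $\log(1/\beta)$ appearing on both
sides. On the left it comes from using all the operators $X_n$; finitely
many of them would give only a multiple of $1/\beta$. On the right it
comes from Lemma \ref{span}, which allows words of length $O(\sqrt K)$ in
weight $K$.}
\end{rema}

\section{Applications}

A finite-dimensional differential module $\M$ over $F(z)$ satisfies
{\it Bombieri's condition} if $\sum_v\mu_v\log(1/R_v(\M))<\infty$, the sum
being over the finite places. A differential operator is a
{\it $G$-operator} if its differential module satisfies this condition. By
theorems of Bombieri and Andr\'e, this is equivalent to the usual
definition by Galochkin's condition on denominators; see
\cite[Chapter IV]{A1} or \cite[Chapter VII]{DGS}.

\begin{thm}\label{main}
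Let $V$ be a simple $C_2$-cofinite vertex operator algebra of CFT type.
Suppose that $V$ and the $V$-modules $W_0,\dots,W_{n+1}$ are defined over a
number field. Then the differential module $\M$ of Section 1 is
finite-dimensional and satisfies Bombieri's condition.
\end{thm}

\pf
If all the $W_i$ are irreducible, combine Theorems \ref{huang} and
\ref{local}. The finitely many omitted places do not affect convergence,
since each $R_v(\M)$ is positive.

In general, enlarge $F$ so that each $W_i$ has a composition series defined
over $F$. This does not change the normalized sum in Bombieri's condition.
The construction of $\M$ is right exact in each $W_i$. Hence $\M$ has a
finite filtration whose successive quotients are quotients of the modules
attached to tuples of composition factors. Bombieri's condition is
preserved by quotients and extensions.
\epf

We use the following theorem of Andr\'e, Chudnovsky and Katz
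\cite[Section 3]{A2}. A $G$-operator is Fuchsian with rational exponents.
At each $\alpha\in\overline{\Q}\cup\{\infty\}$, it has a basis of solutions
which are finite $\overline{\Q}$-linear combinations of functions
\begin{equation}\label{shape}
x^r(\log x)^j\,g(x),\qquad r\in\Q,\quad j\ge0,\quad
g\mbox{ a $G$-function},
\end{equation}
where $x=z-\alpha$, or $x=1/z$ if $\alpha=\infty$.

Consider a product of intertwining operators, possibly logarithmic,
\begin{equation}\label{product}
\langle w_0,\Y_1(w_1,z_1)\cdots\Y_n(w_n,z_n)w_{n+1}\rangle,\qquad
w_i\in W_i.
\end{equation}
The intermediate modules and the $\Y_i$ need not be defined over a number
field. By \cite{H2} and \cite{HLZ}, the product converges for
$|z_1|>\cdots>|z_n|>0$ and continues analytically to the set where the
$z_i$ are distinct and nonzero.

\begin{thm}\label{functions}
Let $V$ and $W_0,\dots,W_{n+1}$ be as in Theorem \ref{main}. Give all the
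$z_i$ except $z=z_l$ distinct nonzero algebraic values. Then there is a
$G$-operator, independent of the $\Y_i$ and of the intermediate modules,
which annihilates every branch of (\ref{product}) as a function of $z$. In
particular, near every $\alpha\in\overline{\Q}\cup\{\infty\}$, each branch
is a finite $\C$-linear combination of functions of the form
(\ref{shape}).
\end{thm}

\pf
Enlarge $F$ so that it contains the fixed $z_i$. Write
$w_0\otimes\cdots\otimes w_{n+1}$ as a complex linear combination of
finitely many tensors $t_1,\dots,t_m\in T$ with constant coefficients.

A branch of (\ref{product}) defines an $R$-linear map $\varphi$ from $T$ to
holomorphic functions of $z$. The Jacobi identity gives $\varphi(J)=0$, and
the $L(-1)$-derivative property gives
$\varphi\circ\nabla=(d/dz)\circ\varphi$. Both identities persist under
analytic continuation.

Let $P\in F(z)[d/dz]$ be the monic operator of least order which kills the
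element $([t_1],\dots,[t_m])$ of $\M^{\oplus m}$. Its differential module
is a submodule of $\M^{\oplus m}$, so $P$ is a $G$-operator by Theorem
\ref{main}. It annihilates each $\varphi(t_i)$, and hence the given branch.
The last assertion follows from the theorem quoted above.
\epf

\begin{cor}
Suppose that a four-point function
$\langle w_0,\Y_1(w_1,1)\Y_2(w_2,z)w_3\rangle$ as in Theorem
\ref{functions} has the expansion $z^r\sum_{j\ge0}a_jz^j$ with algebraic
$a_j$. Then $\sum a_jz^j$ is a $G$-function. In particular, the common
denominator of $a_0,\dots,a_j$ grows at most exponentially in $j$.
\end{cor}

\pf
The series is a solution with algebraic coefficients of a $G$-operator. It
is therefore a $\overline{\Q}$-linear combination of the basis of solutions
at $0$ described above. Compare the terms free of logarithms with exponents
in $r+\Z$.
\epf

\begin{cor}
Under the hypotheses of Theorem \ref{main}, the $p$-curvature of $\M$ is
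nilpotent at all finite places outside a set $S$ for which
$\sum_{v\in S}\mu_v(\log p_v)/p_v<\infty$.
\end{cor}

\pf
For all but finitely many $v$, the $p$-curvature at $v$ is nilpotent if and
only if $R_v(\M)>p_v^{-1/(p_v-1)}$ \cite[Chapter III]{DGS}. Apply Theorem
\ref{main}.
\epf

\begin{rema}
{\rm The $C_1$-cofiniteness of the modules, which suffices for the
existence of the differential equations, does not suffice for Theorem
\ref{functions}. The Fock modules of the Heisenberg vertex operator algebra
are $C_1$-cofinite, and their four-point functions contain factors
$(1-z)^{\lambda\mu}$. If the charges $\lambda$ and $\mu$ are algebraic and
$\lambda\mu$ is irrational, such a function is not annihilated by any
$G$-operator.}
\end{rema}

\end{document}
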